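\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[The entangled biest]{$L^p$ estimates for the entangled biest and its analogues of arbitrary length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $L^p$ estimates (Theorem \ref{main}) for an $n$-linear singular integral in the plane whose functions sit on the sides of a polygon and whose kernel is a product of $n-1$ Hilbert kernels. The estimates include the endpoint $L^2\times\dots\times L^2\to L^{2/n,\infty}$. The case $n=2$ is the triangular Hilbert transform. The biest, the simplex multipliers of every length and their maximal versions arise from special choices of the functions. The proof uses no tiles: an exact decomposition of the symbol leads to a system of quadratic differential equations in the scale parameter, which we control by matrix energies.
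\end{abstract}

\maketitle

\section{Introduction}

The simplex multiplier of length $n$ acts on Schwartz functions on $\R$ by
\[
S_n(f_1,\dots,f_n)(x):=\int_{\xi_1<\dots<\xi_n}\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi i x\xi_j}\,d\xi ,
\qquad \hat f(\xi):=\int f(x)e^{-2\pi i x\xi}\,dx .
\]
Up to minor modifications $S_2$ is the bilinear Hilbert transform, and $S_3$ is the biest. These operators are models for the terms in the eigenfunction expansions of Christ and Kiselev \cite{ck}, where the case of greatest interest is that of $L^2$ functions. The following theorem is due to Lacey and Thiele \cite{lt} for $n=2$, and to Muscalu, Tao and Thiele for $n=3$ \cite{biest} and for all $n$ \cite{simplex}.

\begin{theorem}\label{known}
$S_n$ maps $L^2\times\dots\times L^2$ to $L^{2/n}$.
\end{theorem}

The bilinear Hilbert transform has a second, quite different, extension. This is the triangular Hilbert transform
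\begin{equation}\label{tri}
\mathrm{p.v.}\int_\R F_1(x,u)F_2(u,y)\,\frac{du}{u-x-y};
\end{equation}
see \cite{dt}, \cite{ktz}. It is unchanged when $F_1$ and $F_2$ are multiplied by $e^{i\phi(u)}$ and $e^{-i\phi(u)}$ for an arbitrary real function $\phi$. Operators with such symmetries are called entangled, and wave packet decompositions are poorly suited to them. The first $L^p$ bound for \eqref{tri}, from $L^3\times L^3$ to $L^{3/2}$, was obtained only recently by OpenAI \cite{oai}. Li, Liu, Wang and Wu \cite{llww} then obtained the full open Banach range.

In this paper we bound an operator which contains both extensions. Let $n\ge2$ and let $\ell_0,\dots,\ell_n$ be linear forms on $\R^2$. For Schwartz functions $F_1,\dots,F_n$ on $\R^2$ and $z\in\R^2$ put
\begin{equation}\label{oper}
T(F_1,\dots,F_n)(z):=\mathrm{p.v.}\int_{\R^{n-1}}\prod_{j=1}^nF_j(u_{j-1},u_j)\prod_{j=1}^{n-1}\frac{du_j}{u_j-\ell_j(z)},
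\end{equation}
where $u_0:=\ell_0(z)$ and $u_n:=\ell_n(z)$. More generally, for $m\in L^\infty(\R^{n-1})$ put
\[
T_m(F_1,\dots,F_n)(z):=\int m(\zeta)\prod_{j=1}^n\hat F_j(\xi_j,\xi_j')e^{2\pi i(\xi_j\ell_{j-1}(z)+\xi_j'\ell_j(z))}\,d\xi\,d\xi',
\]
where $\zeta_j:=\xi_j'+\xi_{j+1}$ for $1\le j<n$. Then $T=T_m$ with $m=\prod_j i\pi\sgn\zeta_j$.

For $n=2$ the operator \eqref{oper} includes \eqref{tri}. On the other hand, take $\ell_j(x,y)=y+jx$, let $m$ be the indicator of the negative orthant, and formally set $F_j(u,v)=f_j(v-u)$. Then $T_m$ becomes $S_n$. We therefore call the case $n=3$ the entangled biest. Our main result is as follows.

\begin{theorem}\label{main}
Let $\ell_0,\dots,\ell_n$ be pairwise linearly independent. Let $2\le p_1,\dots,p_n<\infty$ satisfy
\begin{equation}\label{range}
\frac1{p_j}+\frac1{p_{j+1}}>\frac12\qquad(1\le j<n),
\end{equation}
and let $1/p=\sum_j1/p_j$. Then
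\[
\|T(F_1,\dots,F_n)\|_{L^{p,\infty}(\R^2)}\lesssim\prod_{j=1}^n\|F_j\|_{L^{p_j}(\R^2)} .
\]
If all $p_j>2$, then $L^{p,\infty}$ may be replaced by $L^p$. The same estimates hold for $T_m$ when $m$ is the indicator of an orthant.
\end{theorem}

In particular $T$ maps $L^2\times\dots\times L^2$ to $L^{2/n,\infty}$, and $L^q\times\dots\times L^q$ to $L^{q/n}$ for $2<q<4$. We know of no earlier $L^p$ estimate for \eqref{oper} with $n\ge3$.

The freedom to use functions of two variables also allows one to encode a supremum, as was observed for the Carleson operator in \cite{ktz}. For $\alpha\in\R^n$ let
\[
\mathcal C^\alpha(f_1,\dots,f_n)(x):=\sup_{\omega\in\R}\Big|\int_{\xi_1<\dots<\xi_n<\omega}\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi i\alpha_jx\xi_j}\,d\xi\Big| .
\]

\begin{corollary}\label{cor}
Let $n\ge1$, and suppose that $\alpha_a+\dots+\alpha_b\ne0$ whenever $1\le a\le b\le n$. Then $\mathcal C^\alpha$ maps $L^2\times\dots\times L^2$ to $L^{2/n,\infty}$.
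\end{corollary}

For $n=1$ this is Carleson's theorem, and for $n=2$ see \cite{bicarleson}. The general case is the estimate needed to show that upper triangular AKNS systems with $L^2$ potentials have bounded solutions for almost every value of the spectral parameter. It was announced in \cite{simplex}, where its proof was deferred. Here it is a special case of Theorem \ref{main} with $n+1$ functions.

We comment on the hypotheses. The independence assumption cannot simply be dropped, because $\ell_0=\ell_2=y$ and $\ell_1=\ell_3=x+y$ produce the unbounded trilinear operator of \cite{counter}. Concentrating $F_j$ and $F_{j+1}$ on a short interval in their common variable shows that $1/p_j+1/p_{j+1}\le1$ is necessary, so $(2,\dots,2)$ is an endpoint. We do not expect \eqref{range} to be necessary, and we do not obtain strong type bounds when some $p_j=2$. Thus for functions of one variable we recover only the weak type form of Theorem \ref{known}, and only part of the range in \cite{biest}. The operator \eqref{oper} should also be distinguished from the simplex Hilbert transform, which has a single Hilbert kernel and is not treated here.

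The difficulty for $n\ge3$ is the one met in \cite{biest}. The $n-1$ kernels act at independent scales, and the output of one bilinear operation enters the next after a truncation which depends on the scale of the latter. Bounds for \eqref{tri} with fixed inputs therefore cannot be iterated. In \cite{biest} the two scales are decoupled through the geometry of tiles, which is not available to us.

Our proof has two parts. In Section \ref{tree-sec} we write the indicator of an orthant as an exact superposition of symbols indexed by forests of binary trees. Rooted trees were used for a similar purpose in \cite{simplex}. What is useful about the present decomposition is that the partial outputs $G_e^t$ at scale $t$ solve a closed system, schematically $-t\partial_tG_e=\eps B_t(G_{e'},G_{e''})$, where $B_t$ is one scale of a triangular Hilbert transform. By homogeneity, $\eps$ may be taken as small as we please.

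In the second part we place the inputs and all the partial outputs in common energies. We take from \cite{oai} the energy $\tr(AA^*)^{3/2}$, its differentiation along the heat flow, the comparison of its Hessians and the trace inequality in Proposition \ref{trace}. These develop the telescoping arguments of Kova\v c \cite{kovac} and Durcik \cite{durcik}. Resolvent formulas and stopping times were combined with such energies in \cite{llww}. The new step is to show that the motion of the functions $G_e^t$ feeds into the energies at most $O(\eps)$ times what the heat flow dissipates (Lemmas \ref{source} and \ref{motion}). The reason is that the gradient of an energy can itself serve as the third side of a triangle. A good-$\lambda$ inequality in the manner of Burkholder and Gundy \cite{bg} then completes the proof. No result from time-frequency analysis, and no bound for \eqref{tri}, is assumed.

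\section{Notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|$ is at most a constant times $B$. The constant may depend on $n$, the forms, the exponents and fixed auxiliary functions. It never depends on the $F_j$ or on the parameters $\eps,\kappa,\lambda,\vartheta,\gamma$ introduced below. An exponent denoted by $C$ depends only on $n$. We write $\jb{x}:=(1+|x|^2)^{1/2}$, and $D(z,t)$ is the disc with centre $z$ and radius $t$.

For a function $f$ on $\R$ let $f_t(u):=t^{-1}f(u/t)$. We fix an integer $N$, large in terms of $n$, and set
\[
g(u):=(2\pi)^{-1/2}e^{-u^2/2},\qquad h:=g',\qquad w(u):=\jb{u}^{-2N},\qquad \nu:=w*g .
\]
Thus $\nu$ is comparable to $w$, $\nu(u-y)\lesssim\jb{y}^{2N}\nu(u)$, and $t\partial_tg_t=(g'')_t$.

A function of two variables is identified with the integral operator on $L^2(\R)$ of which it is the kernel, and a function of one variable with a multiplication operator. The operator norm is $\|\cdot\|$, and the Hilbert--Schmidt norm is $\|\cdot\|_2$.

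\section{Reduction to trees}\label{tree-sec}

In this section we reduce Theorem \ref{main} to an estimate for a model operator. The later sections use only Definitions \ref{tree-def} and \ref{field-def} from it.

\begin{definition}\label{tree-def}
Let $0\le a<b\le n$ be integers. If $b=a+1$, a \emph{tree} on $[a,b]$ consists of this interval alone. Otherwise it consists of $e=[a,b]$, a tree on $e'=[a,j]$ and a tree on $e''=[j,b]$, for some $a<j<b$. We call $e',e''$ the children of $e$. The members of a tree are its \emph{edges}. Those of length one are \emph{leaves}, and the others are \emph{internal}. A \emph{forest} is a union of trees on $[v_0,v_1],\dots,[v_{r-1},v_r]$, where $0=v_0<\dots<v_r=n$.
\end{definition}

One may picture a tree as a triangulation of a polygon with vertices $a,\dots,b$. A function $G(u_a,u_b)$ attached to the edge $[a,b]$ will also be regarded as a function of $z$, by setting $u_a=\ell_a(z)$ and $u_b=\ell_b(z)$. For $e=[a,b]$ we put $1/p_e:=\sum_{a<j\le b}1/p_j$. By \eqref{range}, $p_e<2$ for every internal edge.

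\begin{definition}\label{field-def}
Fix a tree, functions $\psi_e\in C_c^\infty(\R\setminus\{0\})$, a number $0<\eps\le1$, and a continuous function $0\le\kappa\le1$ supported in some $[t_0,t_1]\subset(0,\infty)$. For a leaf $e=[j-1,j]$ let $G_e^t:=F_j$ and $B_e^t:=0$. For an internal edge $e=[a,b]$ with children $e'=[a,j]$ and $e''=[j,b]$ let
\begin{equation}\label{flow}
\begin{split}
B_e^t(z)&:=\kappa(t)\int_\R G_{e'}^t(\ell_a(z),u)\,G_{e''}^t(u,\ell_b(z))\,(\hat\psi_e)_t(u-\ell_j(z))\,du,\\
G_e^t&:=\eps\int_t^\infty B_e^\sigma\,\frac{d\sigma}\sigma\qquad(t\ge0).
\end{split}
\end{equation}
\end{definition}

The $G_e^t$ are Schwartz functions and are $C^1$ in $t$. The parameter $\eps$ only multiplies $G_e^t$ by $\eps^{b-a-1}$, so we shall be free to choose it.

\begin{theorem}\label{model}
Under the hypotheses of Theorem \ref{main}, for every edge $e=[a,b]$,
\[
\|G_e^0\|_{L^{p_e,\infty}}\lesssim\prod_{a<j\le b}\|F_j\|_{L^{p_j}},
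\]
and $L^{p_e,\infty}$ may be replaced by $L^{p_e}$ if all $p_j>2$. The estimates are uniform in $\kappa$, and in $\psi_e$ from a bounded subset of $C_c^\infty(\R\setminus\{0\})$.
\end{theorem}

We first compute the symbol of $G_e^t$. Write $(ab):=\det(\ell_a,\ell_b)$, so that $(aj)\ell_i=(ij)\ell_a+(ai)\ell_j$. For $a<j<b$ let
\[
L_{ajb}(\zeta):=\sum_{a<i<j}\frac{(ai)}{(aj)}\zeta_i+\zeta_j+\sum_{j<i<b}\frac{(ib)}{(jb)}\zeta_i ,
\]
and write $L_e:=L_{ajb}$ in the situation of \eqref{flow}. If the $F_i$ are plane waves, then the product $G_{e'}G_{e''}$ in \eqref{flow} has frequency $L_e(\zeta)$ in the variable $u$. By Fourier inversion, $G_e^t$ is therefore the operator $T_m$ for the chain $F_{a+1},\dots,F_b$, with symbol
\begin{equation}\label{symbol}
m_e^t(\zeta)=\eps\int_t^\infty\kappa(\sigma)\psi_e(\sigma L_e(\zeta))\,m_{e'}^\sigma(\zeta)\,m_{e''}^\sigma(\zeta)\,\frac{d\sigma}\sigma ,
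\end{equation}
where $m_e^t=1$ for a leaf.

We need three facts about these linear forms. First, the Pl\"ucker relation $(aj)(ib)=(ai)(jb)+(ab)(ij)$ gives
\begin{equation}\label{pluecker}
L_{a'ab}-L_{a'aj}=\frac{(jb)}{(ab)}L_{ajb},\qquad L_{abb'}-L_{jbb'}=\frac{(aj)}{(ab)}L_{ajb}
\end{equation}
for $a'<a$ and $b'>b$ respectively. Second, no two of the $L_{ajb}$ are proportional. Indeed, the variables which occur determine $a$ and $b$. If $L_{ajb}$ and $L_{aj'b}$ were proportional, their coefficients of $\zeta_j$ and $\zeta_{j'}$ would give $(ab)(jj')=0$. Third, the forms $L_e$ of the internal edges of a forest are linearly independent. Indeed, a tree on $[a,b]$ has $b-a-1$ of them, and by induction their vanishing forces $\zeta_{a+1}=\dots=\zeta_{b-1}=0$.

The next lemma is suggested by the order in which the sides of a shrinking polygon disappear, as in the straight skeleton of \cite{skeleton}.

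\begin{lemma}\label{orthant}
Let $c\in\R^{n-1}$ be such that all $L_{ajb}(c)\neq0$, and put $\tau_e:=L_e(\zeta)/L_e(c)$. For a forest $\mathcal F$ let $\chi_{\mathcal F}(\zeta,c)$ be the indicator of the following condition: $\tau_e>0$ for all internal $e\in\mathcal F$, and $\tau_{e'}<\tau_e$ whenever $e'$ is an internal child of $e$. Then for almost every $\zeta$
\[
\prod_{j=1}^{n-1}1_{\zeta_j>0}=\sum_{\mathcal F}\sigma_{\mathcal F}\,\chi_{\mathcal F}(\zeta,c),
\]
where $\sigma_{\mathcal F}\in\{0,\pm1\}$ depends only on $\mathcal F$ and on the signs of the numbers $L_{ajb}(c)$.
\end{lemma}

\begin{proof}
For almost every $\zeta$ the numbers $\tau_{ajb}:=L_{ajb}(\zeta)/L_{ajb}(c)$ are distinct and nonzero. For $\tau>0$ define $\mu_{a,a+1}(\tau):=1$ and, for $b-a\ge2$,
\[
\mu_{ab}(\tau):=\sum_{a<j<b}\sgn L_{ajb}(c)\;1_{0<\tau_{ajb}<\tau}\;\mu_{aj}(\tau_{ajb})\,\mu_{jb}(\tau_{ajb}).
\]
Consider the step function
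\[
Z(\tau):=\sum_{P}\ \prod_{i=1}^{r-1}1_{L_{v_{i-1}v_iv_{i+1}}(\zeta-\tau c)>0}\ \prod_{i=1}^r\mu_{v_{i-1}v_i}(\tau),
\]
where $P=\{0=v_0<\dots<v_r=n\}$ runs over all subsets containing $0$ and $n$.

As $\tau$ passes a value $\tau_{ajb}>0$, only two factors change. The indicator of $L_{ajb}(\zeta-\tau c)>0$ jumps by $-\sgn L_{ajb}(c)$, and $\mu_{ab}$ jumps by $\sgn L_{ajb}(c)\,\mu_{aj}\mu_{jb}$. Pair each $P$ in which $a,j,b$ are consecutive with $P\setminus\{j\}$. At this value of $\tau$ we have $L_{ajb}(\zeta-\tau c)=0$, so by \eqref{pluecker} the remaining factors of the two terms agree. Hence their jumps cancel, and $Z$ is constant off the finite set of the $\tau_{ajb}$.

For small $\tau$ only $P=\{0,\dots,n\}$ contributes, and $Z(\tau)$ is the left side of the claim. For large $\tau$ the indicators depend only on the signs of the $L_{ajb}(c)$, and expanding the $\mu_{ab}$ gives the right side.
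\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{model}]
Replacing $\ell_j$ by $-\ell_j$ and reflecting the variable $u_j$ changes the sign of $\zeta_j$. It thus suffices to treat the positive orthant.

Average Lemma \ref{orthant} in $c$ against a smooth probability density, supported in a closed ball on which no $L_{ajb}$ vanishes. Fix $\mathcal F$, and let $e$ run over its internal edges. By linear independence the vector $(L_e(c))_e$ has a smooth density $\Theta(y)$, with compact support disjoint from the coordinate hyperplanes. Substituting $y_e=t_eL_e(\zeta)$, so that $t_e=1/\tau_e$, we see that the average of $\chi_{\mathcal F}$ is
\[
\int\tilde\Theta\big((t_eL_e(\zeta))_e\big)\prod_e\frac{dt_e}{t_e},\qquad \tilde\Theta(y):=\Theta(y)\prod_e|y_e| .
\]
The integral is over all $t_e>0$ such that $t_{e'}>t_e$ whenever $e'$ is an internal child of $e$.

As in \cite{biest}, a Fourier series expansion gives $\tilde\Theta(y)=\sum_kc_k\prod_e\psi_{e,k}(y_e)$, where $c_k$ decreases rapidly and the $\psi_{e,k}$ lie in a bounded subset of $C_c^\infty(\R\setminus\{0\})$. (A small power of the Fourier coefficient is absorbed in each $\psi_{e,k}$.) Insert the factors $\kappa(t_e)$ in the $k$th integral. By \eqref{symbol}, the resulting operator is the pointwise product of the functions $G_e^0$, with $\eps=1$, over the maximal edges of $\mathcal F$. Theorem \ref{model} and H\"older's inequality bound it uniformly in $k$ and $\kappa$.

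As $\kappa\uparrow1$ the symbols converge boundedly, so the outputs converge pointwise and Fatou's lemma applies. Finally we may sum in $k$, since $L^p$ and $L^{p,\infty}$ have equivalent quasi-norms of which some positive power is subadditive.
\end{proof}

It remains to prove Theorem \ref{model}. We may assume that the edge in question is $[0,n]$, and from now on we fix a tree on $[0,n]$.

\section{Size estimates}\label{size-sec}

\begin{definition}
Let $\lambda>0$. A pair $(z,t)\in\R^2\times(0,\infty)$ is \emph{$\lambda$-bad} if
\[
\|G_e^t\|_{L^2(D(z,t))}>t\lambda^{1/p_e}
\]
for some edge $e$. Let $d_\lambda(z)$ be the supremum of $(2t'-|z-z'|)_+$ over all $\lambda$-bad pairs $(z',t')$, or zero if there are none. Let $\Omega_\lambda:=\{d_\lambda>0\}$.
\end{definition}

The functions $G_e^t$ form a bounded set in the Schwartz space, and for internal $e$ they vanish when $t>t_1$. Hence there are no bad pairs for large $\lambda$. For $\lambda\le1$, a bad pair has $t+|z|$ at most a constant times $\lambda^{-1/p_*}$, where $p_*:=\min_jp_j$. Thus $d_\lambda$ is $1$-Lipschitz with compact support, it decreases as $\lambda$ increases, and
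\begin{equation}\label{apriori}
\sup_{\lambda>0}\lambda^{2/p_*}|\Omega_\lambda|<\infty .
\end{equation}
This bound depends on $\kappa$ and the $F_j$, and will be used only qualitatively. Letting $t\to0$ we also have
\begin{equation}\label{outside}
|G_e^0(z)|\le\lambda^{1/p_e}\qquad(z\notin\Omega_\lambda).
\end{equation}

Multiplying each $F_j$ by $\lambda^{-1/p_j}$ multiplies $G_e^t$ by $\lambda^{-1/p_e}$. Until Section \ref{proof-sec} we therefore take $\lambda=1$, and write
\[
d:=d_1,\qquad \rho(z,t):=1+\frac{d(z)}t .
\]
Note that $\rho(z+t\theta,t)\lesssim\jb\theta\rho(z,t)$.

\begin{lemma}\label{size}
For every edge $e$ of length $|e|$ and every $(z,t)$,
\begin{equation}\label{size-est}
\|G_e^t\|_{L^2(D(z,t))}+\|B_e^t\|_{L^2(D(z,t))}\lesssim t\rho(z,t)^{|e|}.
\end{equation}
If $d(z)\le8t$, then
\begin{equation}\label{slow}
\Big\|\sup_{t/8\le\sigma\le8t}|G_e^\sigma-G_e^t|\Big\|_{L^2(D(z,t))}\lesssim\eps t .
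\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|e|$. In \eqref{flow}, split the $u$ integral into the intervals $\ell_j(z)+t[k,k+1]$, $k\in\mathbb Z$. On the $k$th interval the kernel is $t^{-1}$ times a rapidly decreasing function of $k$. The two children are evaluated there on $O(1)$ discs of radius $t$, within distance $O(\jb kt)$ of $z$. The Cauchy--Schwarz inequality in $u$ and the induction hypothesis give the bound for $B_e^t$.

Next let $t':=t+d(z)=t\rho(z,t)$. The pair $(z,t')$ is not bad, since otherwise $d(z)\ge2t'$. So $\|G_e^{t'}\|_{L^2(D(z,t))}\le t'$, which suffices for a leaf. For an internal edge we add
\[
\int_t^{t'}\|B_e^\sigma\|_{L^2(D(z,\sigma))}\frac{d\sigma}\sigma\lesssim\int_t^{t'}(t'/\sigma)^{|e|}\,d\sigma\lesssim t\rho^{|e|}.
\]
This proves \eqref{size-est}. Integrating $\eps|B_e^\sigma|$ over $t/8\le\sigma\le8t$ gives \eqref{slow}.
\end{proof}

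\section{Matrix energies}

Let $M\ge0$ be a trace class operator on a Hilbert space. For self-adjoint operators $X$ and $H$, with $X$ Hilbert--Schmidt and $H$ bounded, define
\begin{align*}
q(M;X)&:=\int_0^\infty\tr\big((M+s)^{-1}X(M+s)^{-1}X\big)\,s^{1/2}\,ds,\\
Q(M;H)&:=\int_0^\infty\tr\Big(\frac M{M+s}H\frac M{M+s}H\Big)\,s^{1/2}\,ds .
\end{align*}
These are nonnegative quadratic forms in $X$ and $H$; the first may be infinite. Since inversion reverses the order of positive operators, $q$ decreases and $Q$ increases with $M$. They are homogeneous in $M$ of degrees $-1/2$ and $3/2$. Thus, if $M\le KM'$, then
\begin{equation}\label{order}
q(M';X)\le K^{1/2}q(M;X),\qquad Q(M;H)\le K^{3/2}Q(M';H).
\end{equation}
For a Hilbert--Schmidt operator $A$, the identity $A(A^*A+s)^{-1}A^*=AA^*(AA^*+s)^{-1}$ gives
\begin{equation}\label{switch}
q(A^*A;A^*HA)=Q(AA^*;H).
\end{equation}
We shall also use the formula
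\begin{equation}\label{integral}
\int_0^\infty\frac{s^{1/2}\,ds}{(x^2+s)(y^2+s)}=\frac\pi{x+y}\qquad(x,y\ge0).
\end{equation}
Together with the singular value decomposition of $A$, it shows that
\begin{equation}\label{crude}
q(A^*A;A^*A')\le\pi\|A\|\,\|A'\|_2^2
\end{equation}
whenever $A^*A'$ is self-adjoint.

The form $q$ is a multiple of the Hessian of $\tr M^{3/2}$. To avoid questions of differentiability we take $\gamma>0$ and work with
\[
\varphi(x):=\int_\gamma^\infty\Big(\frac xs-\log\Big(1+\frac xs\Big)\Big)s^{1/2}\,ds,\qquad
\varphi'(x)=\int_\gamma^\infty\Big(\frac1s-\frac1{x+s}\Big)s^{1/2}\,ds .
\]
Then $0\le\varphi'(x)\le\pi x^{1/2}$ and $0\le\varphi(x)\lesssim x^{3/2}$. The function $\tr\varphi(AA^*)=\tr\varphi(A^*A)$ is smooth in the Hilbert--Schmidt operator $A$. Differentiating the resolvent along a smooth family $M\geq 0$ gives
\begin{equation}\label{hessian}
\partial\tr\varphi(M)=\tr(\varphi'(M)\partial M),\qquad
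\partial^2\tr\varphi(M)=\tr(\varphi'(M)\partial^2M)+q^\gamma(M;\partial M).
\end{equation}
Here $q^\gamma$ is defined like $q$, with the integral restricted to $s>\gamma$. In an eigenbasis of $M$ with eigenvalues $x_i^2$, the $(i,k)$ entry of $\partial(\varphi'(M))$ is that of $\partial M$ times a number between $0$ and $\pi/(x_i+x_k)$. Consequently
\begin{equation}\label{lipschitz}
\|\partial(\varphi'(M))\,M^{1/2}\|_2\le\pi\|\partial M\|_2 .
\end{equation}

The second inequality below is a form of the mixed trace estimate of \cite{oai}. We give a short proof in the Appendix.

\begin{proposition}\label{trace}
For $i\in\mathbb Z/3\mathbb Z$ let $M_i\ge0$ be trace class and $H_i$ bounded and self-adjoint on a Hilbert space $\mathcal H_i$. Let $Y_i:\mathcal H_{i+1}\to\mathcal H_i$ satisfy $Y_iY_i^*\le M_i$ and $Y_i^*Y_i\le M_{i+1}$. Then, with absolute constants,
\begin{align}
\|Y_1H_2Y_2\|_2^2&\lesssim\|M_2\|^{1/2}Q(M_2;H_2),\label{trace-1}\\
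|\tr(H_1Y_1H_2Y_2H_3Y_3)|&\lesssim\max_i\|H_i\|\sum_iQ(M_i;H_i).\label{trace-2}
\end{align}
\end{proposition}

\section{Single scale estimates}

We call $a,b\in\{0,\dots,n\}$ \emph{neighbours} if they are the endpoints of an edge. For $e=[a,b]$ we write $G_{ab}:=G_e$ and $G_{ba}:=G_e^*$, and similarly for $B$. Formula \eqref{flow} has the same form in both orientations, with the kernel conjugated. A superscript $t$ is omitted when no confusion can arise.

Given $(z,t)$ and a function $f$ on $\R$, we write
\[
f^a(u):=f_t(u-x_a),\qquad x_a:=\ell_a(z).
\]
For a kernel $Y(u_a,u_b)$ put $\tilde Y:=\sqrt{\nu^a}\,Y\sqrt{\nu^b}$ and $\|Y\|_{z,t}:=\|\tilde Y\|_2$. With $b,c$ running over the neighbours of $a$, define the block operator
\[
\Gamma_a(f):=\big(\sqrt{\nu^b}\,G_{ba}^t\,f\,G_{ac}^t\sqrt{\nu^c}\big)_{b,c}.
\]
The quantities which will turn out to be integrable over all scales are
\begin{gather*}
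q_a(z,t):=q\big(\Gamma_a(g^a);\Gamma_a(h^a)\big),\qquad
\Delta(z,t)^2:=\sum_e\|G_e^t-G_e^{t/2}\|_{z,t}^2,\\
\eta_0(z,t)^2:=\Delta(z,t)^2+\sum_aq_a(z,t/2),\qquad
\eta(z,t)^2:=\int_{\R^2}\eta_0(z+t\theta,t)^2\,\frac{d\theta}{\jb\theta^{3n+4}} .
\end{gather*}
By Lemma \ref{size}, \eqref{crude} and the bound $g+h^2/g\lesssim\nu$, we have
\begin{equation}\label{tame}
\|G_e^t\|_{z,t}+\|G_e^{t/2}\|_{z,t}\lesssim\rho^n,\qquad q_a+\eta_0^2+\eta^2\lesssim\rho^{3n}.
\end{equation}
Comparing weights, we also have
\begin{equation}\label{compare}
\Delta(z,t)\lesssim\jb\theta^{2N}\Delta(z+t\theta,t),\qquad \eta(z+t\theta,t)\lesssim\jb\theta^C\eta(z,t).
\end{equation}
In what follows, powers $\jb\theta^{O(N)}$ will be integrated only against Schwartz functions. The exponents $C$ do not depend on $N$.

For $\theta\in\R^2$ define the operators
\[
R_a:=\sum_b\tilde G_{ab}^{t/2}(\tilde G_{ab}^{t/2})^*,\qquad
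H_a^\theta(u):=\frac{h_{t/2}(u-\ell_a(z+t\theta))}{\nu^a(u)} ,
\]
where all weights are taken at $(z,t)$.

\begin{lemma}\label{probe}
We have $\|H_a^\theta\|\lesssim\jb\theta^{2N}$ and $Q(R_a;H_a^\theta)\lesssim\jb\theta^{4N}\eta_0(z+t\theta,t)^2$.
\end{lemma}

\begin{proof}
The first bound is clear. For the second, replace the weights $\nu^b$ in $R_a$ by those at $(z+t\theta,t/2)$, keeping $\nu^a$. By \eqref{order} this costs a factor $O(\jb\theta^{3N})$. By \eqref{switch} the resulting quantity equals
\[
q\big(\Gamma(\nu^a);\Gamma(h_{t/2}(\cdot-y))\big),\qquad y:=\ell_a(z+t\theta),
\]
where $\Gamma$ denotes $\Gamma_a$ at $(z+t\theta,t/2)$. Since $g_{t/2}(\cdot-y)\lesssim\jb\theta^{2N}\nu^a$, a second use of \eqref{order} bounds this by $O(\jb\theta^Nq_a(z+t\theta,t/2))$.
\end{proof}

\begin{definition}
A kernel $Y(u_a,u_b)$ is \emph{$\Lambda$-dominated} at $(z,t)$ if $\tilde Y=Y'+Y''$, where
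\[
Y'Y'^*\le\Lambda^2R_a,\qquad Y'^*Y'\le\Lambda^2R_b,\qquad\|Y''\|_2\le\Lambda\Delta(z,t).
\]
\end{definition}

This notion is preserved by taking adjoints, and it implies $\|Y\|_{z,t}\lesssim\Lambda\rho^n$. Each $G_{ab}^t$ is $1$-dominated.

\begin{lemma}\label{dominated}
Let $Y_1(u_a,u_j)$, $Y_2(u_j,u_b)$ and $Y_3(u_b,u_a)$ be $1$-dominated at $(z,t)$. Then
\begin{align}
\|\tilde Y_1H_j^\theta\tilde Y_2\|_2&\lesssim\rho^C\jb\theta^{O(N)}\eta_0(z+t\theta,t),\label{first}\\
|\tr(H_a^{\theta_1}\tilde Y_1H_j^{\theta_2}\tilde Y_2H_b^{\theta_3}\tilde Y_3)|&\lesssim\rho^C\prod_{i}\jb{\theta_i}^{O(N)}\sum_{i}\eta_0(z+t\theta_i,t)^2.\label{second}
\end{align}
In \eqref{first} we allow $a=b$.
\end{lemma}

\begin{proof}
Expand $\tilde Y_i=Y_i'+Y_i''$. The terms containing only the $Y_i'$ are bounded by Proposition \ref{trace} and Lemma \ref{probe}. Each of the other terms in \eqref{first} has a factor $\Delta$.

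In \eqref{second}, consider a term with exactly one double prime, say on $Y_3$. It is at most
\[
\|H_a^{\theta_1}\|\,\|H_b^{\theta_3}\|\,\|Y_3''\|_2\,\|Y_1'H_j^{\theta_2}Y_2'\|_2,
\]
and we apply \eqref{trace-1} to the last factor. A term with two or three double primes has a factor $\Delta^2$. The claims now follow from \eqref{tame} and \eqref{compare}.
\end{proof}

\begin{lemma}\label{small}
We have
\[
\|\Gamma_a(h^a)\|_2+\|B_e^t\|_{z,t}\lesssim\rho^C\eta .
\]
The same holds if, in the formula for $B_e^t$, the kernel $\hat\psi_e$ is replaced by any fixed function $k$ with $\hat k\in C_c^\infty(\R\setminus\{0\})$.
\end{lemma}

\begin{proof}
By translation and dilation we may take $(z,t)=(0,1)$. If $f=h$ or $f=k$, then $\hat f/\widehat{h_{1/2}}$ is a Schwartz function. So for each vertex $j$ we can write
\[
f(u)=\int_{\R^2}c(\theta)\,h_{1/2}(u-\ell_j(\theta))\,d\theta
\]
with $c$ Schwartz. The bound for $\Gamma_a(h^a)$ now follows by applying \eqref{first} to each block.

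For $B_e$ this representation gives
\[
B_e(z')=\kappa(1)\int c(\theta-z')\,\Pi^\theta(z')\,d\theta,\qquad \Pi^\theta:=G_{aj}\,h_{1/2}(\cdot-\ell_j(\theta))\,G_{jb}.
\]
The weight $\varpi(z'):=\nu(\ell_a(z'))\nu(\ell_b(z'))$ satisfies $|c(\theta-z')|\varpi(z')\lesssim\jb\theta^{-2N}\varpi(z'-\theta)$. By the Cauchy--Schwarz inequality, and \eqref{first} at the point $(\theta,1)$ with no shift,
\[
\|B_e\|_{0,1}^2\lesssim\int\jb\theta^{-2N}\|\Pi^\theta\|_{\theta,1}^2\,d\theta
\lesssim\rho^C\int\jb\theta^{C-2N}\eta_0(\theta,1)^2\,d\theta\lesssim\rho^C\eta^2 .\qedhere
\]
\end{proof}

A single power of $\eta$ is not integrable over the scales. The next lemma gains a second power when $B_{ab}$ is paired with a dominated kernel that varies slowly in $z$.

\begin{lemma}\label{source}
Fix $t$ and neighbours $a,b$. Let $Y_z(u_a,u_b)$ be a family of bounded kernels which is $C^1$ in $z$. Suppose that $Y_z$ is $\Lambda(z)$-dominated at $(z,t)$, and let
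\[
\beta(z):=\big\|\sqrt{g^a}\,(t\nabla_zY_z)\sqrt{g^b}\big\|_2 .
\]
Then
\[
\iint\overline{Y_z}\,B_{ab}\,g^ag^b\,du_a\,du_b=t\dv_zV+O\big(\rho^C(\Lambda\eta^2+\beta\eta)\big)
\]
for a $C^1$ vector field $V$ with $|V|\lesssim\rho^C\Lambda$.
\end{lemma}

\begin{proof}
We may take $t=1$ and assume that the edge is internal. Let $j$ be its splitting vertex, and write $\ell_j=c_1\ell_a+c_2\ell_b$, where $c_1c_2\ne0$. The left side equals
\begin{equation}\label{pairing}
\kappa(1)\iiint\overline{Y_z(u_a,u_b)}\,G_{aj}(u_a,u_j)\,G_{jb}(u_j,u_b)\,K\,du_a\,du_j\,du_b
\end{equation}
with $K=g^a(u_a)g^b(u_b)k(u_j-c_1u_a-c_2u_b)$ and $\hat k\in C_c^\infty(\R\setminus\{0\})$. Let $k_r$ be the $r$th Schwartz antiderivative of $k$, evaluated at the same argument. Use $x_a,x_b$ as coordinates for $z$. Since $\partial_{u_a}+\partial_{x_a}$ and $\partial_{u_b}+\partial_{x_b}$ annihilate $g^ag^b$, we have
\begin{align*}
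c_1c_2K&=(\partial_{u_a}+\partial_{x_a})(\partial_{u_b}+\partial_{x_b})(g^ag^bk_2)\\
&=\partial_{u_a}\partial_{u_j}\partial_{u_b}(g^ag^bk_3)+\partial_{x_a}K_1+\partial_{x_b}K_2,
\end{align*}
where $K_1:=-c_2g^ag^bk_1$ and $K_2:=h^ag^bk_2-c_1g^ag^bk_1$.

Consider the first term, say at $z=0$. The Fourier transform of $g^ag^bk_3$ is
\[
\hat g(\xi_a+c_1\xi_j)\,\hat g(\xi_b+c_2\xi_j)\,\hat k_3(\xi_j).
\]
This remains a Schwartz function after division by $\hat g(\xi_a/2)\hat g(\xi_j/2)\hat g(\xi_b/2)$. Hence the first term equals
\[
\int_{\R^6}c(\theta)\,h_{1/2}(u_a-\ell_a(\theta_1))\,h_{1/2}(u_j-\ell_j(\theta_2))\,h_{1/2}(u_b-\ell_b(\theta_3))\,d\theta
\]
with $c$ Schwartz. By \eqref{second}, it contributes $O(\rho^C\Lambda\eta^2)$ to \eqref{pairing}.

Let $V_i$ be the expression \eqref{pairing} with $K_i$ in place of $K$. The other two terms contribute $\partial_{x_a}V_1+\partial_{x_b}V_2$, minus the terms in which the derivative falls on $Y_z$. In all of these expressions the $u_j$ integral produces $B_{ab}$ with kernel $k_1$ or $k_2$. We apply the Cauchy--Schwarz inequality in $(u_a,u_b)$, the bound $g+h^2/g\lesssim\nu$, and Lemma \ref{small}. This shows that the terms with $\nabla_zY_z$ are $O(\rho^C\beta\eta)$ and, using \eqref{tame}, that $|V_i|\lesssim\rho^C\Lambda$.
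\end{proof}

\section{Energy estimates}

Let $0<\vartheta<1$, and write $d_+:=d_\vartheta\ge d$ and $\Omega_+:=\Omega_\vartheta$. We work in the region between the two stopping heights,
\[
U:=\{(z,t):\max(d(z),t_0)<t<d_+(z)\},\qquad [f]:=\iint_Uf(z,t)\,\frac{dz\,dt}t .
\]
The set $U$ has finite measure, and $\rho\le2$ on its closure. The purpose of this section is to prove the following estimate.

\begin{proposition}\label{energy}
If $\eps$ is smaller than a constant independent of $\vartheta$, then $[\eta^2]\lesssim|\Omega_+|$.
\end{proposition}

We call a function \emph{negligible} if it is a sum of $O(1)$ terms $t\partial_tV$ or $t\partial_vV$, where $v\in\R^2$ is fixed, $V$ and the indicated derivative are continuous, and $V=O(1)$ on $U$.

\begin{lemma}\label{boundary}
If $f$ is negligible, then $[f]=O(|\Omega_+|)$. If $0\le f\lesssim\rho^{3n}$, $\theta\in\R^2$ and $1/2\le r\le1$, then
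\begin{equation}\label{shift}
[f(z+t\theta,rt)]\le[f]+O(\jb\theta^{3n+1}|\Omega_+|).
\end{equation}
\end{lemma}

\begin{proof}
The region $U$ lies between two $1$-Lipschitz graphs over $\Omega_+$, so the first claim follows from the divergence theorem.

The map $(z,t)\mapsto(z',t'):=(z+t\theta,rt)$ preserves the measure $dz\,dt/t$, and $f\lesssim\jb\theta^{3n}$ on the image of $U$. Suppose that $(z,t)\in U$ but $(z',t')\notin U$. There are three cases.
\begin{itemize}
\item If $t'\le t_0$, then $t_0<t\le2t_0$ and $z\in\Omega_+$.
\item If $t'\ge d_+(z')$, then $t<d_+(z)\lesssim\jb\theta t$.
\item If $t'\le d(z')$, then $t'\le d(z')\lesssim\jb\theta t'$.
\end{itemize}
Each case describes a set of measure $O(\jb\theta|\Omega_+|)$. This proves \eqref{shift}.
\end{proof}

We use two kinds of energies, one for each edge and one for each vertex:
\begin{align*}
E_{ab}(z,t)&:=\tr\varphi(AA^*),& A&:=\sqrt{g^a}\,G_{ab}\sqrt{g^b};\\
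E_a(z,t)&:=\tr\varphi(AA^*),& A&:=\big(\sqrt{g^a}\,G_{ab}\sqrt{\nu^b}\big)_b .
\end{align*}
In the second line $A$ is a row of blocks, indexed by the neighbours of $a$. We may also regard these energies as functions of independent centres $x_0,\dots,x_n$, and we write $\partial_c:=t\,\partial/\partial x_c$. Then
\[
t\partial_v=\sum_c\ell_c(v)\partial_c\qquad(v\in\R^2).
\]
By \eqref{hessian} and \eqref{tame}, each energy $E$ and its derivatives $\partial_cE$ are $O(1)$ on $U$.

The energies depend on $t$ through the weights and through the functions $G_{ab}^t$. We deal with the latter dependence first.

\begin{lemma}\label{motion}
Let $E$ be $E_{ab}$ or $E_a$. On $U$, the part of $t\partial_tE$ which comes from differentiating the functions $G^t$ is the sum of a negligible function and $O(\eps\eta^2)$.
\end{lemma}

\begin{proof}
We treat $E_a$. The argument for $E_{ab}$ is the same, with a single block, with $g^b$ in place of $\nu^b$, and with $y=0$ below.

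Write $A=\sqrt{g^a}\,\mathbf G$, where $\mathbf G:=(G_{ac}\sqrt{\nu^c})_c$. Let $\phi(x):=\varphi'(x)/x$, and define
\[
W:=\phi(A^*A)A^*,\qquad Y_b:=\mathbf G\,W\sqrt{g^a}\,G_{ab}.
\]
Then $\|W\|\le\pi$. The kernels $Y_b=Y_{b,z}$ are bounded and smooth in $z$, and
\begin{equation}\label{twoways}
\sqrt{g^a}\,Y_b=\varphi'(AA^*)\sqrt{g^a}\,G_{ab},\qquad\big(Y_b\sqrt{\nu^b}\big)_b=\mathbf G\,\varphi'(A^*A).
\end{equation}
Since $t\partial_tG_{ab}=-\eps B_{ab}$, the quantity to be estimated is
\begin{equation}\label{feed}
-2\eps\re\sum_b\iint\overline{Y_b}\,B_{ab}\,g^a\nu^b\,du_a\,du_b .
\end{equation}
For each neighbour $b$ let $v_b\in\R^2$ satisfy $\ell_a(v_b)=0$ and $\ell_b(v_b)=1$. Moving from $z$ to $z+tyv_b$ fixes the centre $x_a$ and shifts $x_b$ by $ty$.

We claim first that $Y_b$ varies slowly:
\begin{equation}\label{slowY}
\big\|\sqrt{g^a}\,(t\nabla_zY_b)\sqrt{\nu^b}\big\|_2\lesssim\rho^C\eta .
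\end{equation}
For the derivative in $x_a$ we use the second formula in \eqref{twoways}, in which $\mathbf G$ does not depend on $x_a$. By \eqref{lipschitz} and Lemma \ref{small}, this derivative contributes at most $\pi\|\Gamma_a(h^a)\|_2\lesssim\rho^C\eta$. For the derivative in $x_c$, with $c$ a neighbour of $a$, we use the first formula. By \eqref{lipschitz} the contribution is at most
\[
\pi\big\|\sqrt{g^a}\,G_{ac}\,(\nu')^c\,G_{ca}\sqrt{g^a}\big\|_2 .
\]
Now $\nu'=w*h$ and $g\lesssim\nu$. So this is bounded by the integral against $w(y)\,dy$ of $\|\Gamma_c(h^c)\|_2$, taken at $(z+tyv_c,t)$. Lemma \ref{small} and \eqref{compare} give \eqref{slowY}.

Next let $z':=z+tyv_b$ with $y\in\R$. We claim that $Y_{b,z}$ is $\Lambda$-dominated at $(z',t)$, with
\begin{equation}\label{domY}
\Lambda\lesssim\jb y^N\rho(z',t)^n .
\end{equation}
With the outer weights taken at $(z',t)$, we have $\tilde Y_b=X_1WX_2$, where $X_1:=\sqrt{\nu^a}\,\mathbf G$ and $X_2:=\sqrt{g^a}\,G_{ab}\sqrt{\nu^b}$. Let $X_1',X_2'$ be obtained by replacing $G^t$ with $G^{t/2}$. The weights inside $\mathbf G$ are $O(\jb y^{2N})$ times those at $z'$, and $g^a\lesssim\nu^a$. Hence, with $R_a,R_b,\Delta$ taken at $(z',t)$,
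\begin{gather*}
X_1'X_1'^*\lesssim\jb y^{2N}R_a,\qquad X_2'^*X_2'\lesssim R_b,\\
\|X_1-X_1'\|_2\lesssim\jb y^N\Delta,\qquad\|X_2-X_2'\|_2\lesssim\Delta .
\end{gather*}
We leave $W$ unchanged and set $Y':=X_1'WX_2'$. Then \eqref{domY} follows from \eqref{tame}.

Finally, use $\nu=w*g$ to write $\nu^b$ in \eqref{feed} as the integral against $w(y)\,dy$ of the Gaussians $g^b$ at $z'=z+tyv_b$. For each $y$, apply Lemma \ref{source} at $z'$ to the family $z'\mapsto Y_{b,z'-tyv_b}$. If $(z,t)\in U$, then \eqref{domY}, \eqref{slowY} and \eqref{compare} give
\[
\Lambda\lesssim\jb y^{N+C},\qquad\beta\lesssim\jb y^N\eta(z,t),\qquad\rho(z',t)\lesssim\jb y,\qquad\eta(z',t)\lesssim\jb y^C\eta(z,t).
\]
Since $\int w(y)\jb y^{N+C}dy<\infty$ for $N$ large, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Put $J:=|\Omega_+|+\eps[\eta^2]$, which is finite by \eqref{tame}. We write $f\equiv f'$ if, on $U$, the difference $f-f'$ is the sum of a negligible function and $O(\eps\eta^2)$. In that case $[f]=[f']+O(J)$ by Lemma \ref{boundary}.

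For neighbours $a,b$ let
\[
M_{ab}(f):=\sqrt{g^a}\,G_{ab}\,f^b\,G_{ba}\sqrt{g^a},\qquad q_{ab}:=q\big(M_{ab}(g);M_{ab}(h)\big).
\]
As in \eqref{tame}, $q_{ab}\lesssim\rho^{3n}$. A superscript $\gamma$ indicates that $q^\gamma$ is used in place of $q$.

We begin with the edge energies. The operator $AA^*$ is linear in $g^b$, the operator $A^*A$ is linear in $g^a$, and $t\partial_tg^c=\partial_c^2g^c$. By \eqref{hessian} and Lemma \ref{motion},
\[
t\partial_tE_{ab}\equiv\partial_a^2E_{ab}+\partial_b^2E_{ab}-q_{ab}^\gamma-q_{ba}^\gamma .
\]
Since $x_a,x_b$ are coordinates for $z$, all three derivatives are negligible. Integrating and letting $\gamma\to0$, we obtain
\begin{equation}\label{edges}
[q_{ab}]\lesssim J .
\end{equation}

Now fix a vertex $a$, and let $M:=AA^*=\sum_bM_{ab}(\nu)$. Here $A^*A=\Gamma_a(g^a)$. We have $t\partial_t\nu_t=(\dot\nu)_t$, where
\[
\dot\nu:=\Big(\Big(w+\frac{\jb\cdot^{2-2N}}{2N-2}\Big)*g\Big)''.
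\]
The same computation as before gives
\[
q_a^\gamma\equiv\partial_a^2E_a+\sum_b\tr\big(\varphi'(M)M_{ab}(\dot\nu)\big).
\]
Choose $v$ with $\ell_a(v)=1$, and let $\partial':=\sum_b\ell_b(v)\partial_b$, the sum being over the neighbours of $a$. Then $(\partial_a^2-\partial'^2)E_a=t\partial_v(\partial_a-\partial')E_a$ is negligible. Each summand of $M$ depends on only one of the centres $x_b$. So \eqref{hessian}, applied to $\partial'^2E_a$, gives
\begin{equation}\label{vertex}
q_a^\gamma\equiv q^\gamma(M;\partial'M)+\sum_b\tr\big(\varphi'(M)M_{ab}(f_b'')\big).
\end{equation}
Here $f_b''=\dot\nu+\ell_b(v)^2\nu''$, so that $f_b=w_b*g$ with $|w_b|\lesssim\jb\cdot^{2-2N}$.

With $v_b$ as in the proof of Lemma \ref{motion}, we have $M_{ab}(f_b'')=-t\partial_{v_b}M_{ab}(f_b')$. Also $\tr(\varphi'(M)M_{ab}(f_b'))=O(1)$ on $U$, by Lemma \ref{size}. Up to a negligible function, the $b$th trace in \eqref{vertex} therefore equals $\tr\big(t\partial_{v_b}(\varphi'(M))\,M_{ab}(f_b')\big)$. This is the bilinear form of $q^\gamma(M;\cdot)$ evaluated at $t\partial_{v_b}M$ and $M_{ab}(f_b')$. Both $\partial'M$ and $t\partial_{v_b}M$ are linear combinations of the operators $M_{ac}(\nu')$. By the Cauchy--Schwarz inequality, it remains to bound
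\[
q\big(M;M_{ab}(\tilde w*h)\big),\qquad\text{where }|\tilde w|\lesssim\jb\cdot^{2-2N}.
\]

Since $M_{ab}(g(\cdot-y))\lesssim\jb y^{2N}M$, inequality \eqref{order} gives
\[
q\big(M;M_{ab}(h(\cdot-y))\big)\lesssim\jb y^Nq_{ab}(z+tyv_b,t).
\]
By the Minkowski and Cauchy--Schwarz inequalities,
\begin{align*}
q\big(M;M_{ab}(\tilde w*h)\big)&\lesssim\Big(\int\jb y^{2-3N/2}q_{ab}(z+tyv_b,t)^{1/2}\,dy\Big)^2\\
&\lesssim\int\jb y^{-N}q_{ab}(z+tyv_b,t)\,dy .
\end{align*}
We integrate over $U$, using \eqref{shift} and \eqref{edges}, and then let $\gamma\to0$ in \eqref{vertex}. This gives $[q_a]\lesssim J$.

Finally,
\[
\Delta(z,t)^2\lesssim\eps^2\sum_e\int_{1/2}^1\|B_e^{rt}\|_{z,rt}^2\,dr .
\]
So $[\Delta^2]\lesssim J$ by Lemma \ref{size}, \eqref{shift} and Lemma \ref{small}. Two more applications of \eqref{shift} give
\[
[\eta^2]\lesssim[\eta_0^2]+|\Omega_+|\lesssim[\Delta^2]+\sum_a[q_a]+|\Omega_+|\lesssim|\Omega_+|+\eps[\eta^2].
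\]
For small $\eps$ the last term can be absorbed on the left.
\end{proof}

\section{Proof of Theorem \ref{model}}\label{proof-sec}

We first show that little $L^2$ mass is created between the two stopping heights. Let $\chi>1$ be the minimum of $2/p_e$ over the internal edges, and let $\eps$ be as in Proposition \ref{energy}.

\begin{lemma}\label{mass}
For every internal edge $e=[a,b]$,
\[
\int_{\Omega_+}|G_e^{d(z)}(z)|^2\,dz\lesssim(\vartheta^\chi+\eps)|\Omega_+| .
\]
\end{lemma}

\begin{proof}
Let $P(z,t):=\overline{G_e^t(z)}B_e^t(z)$. This vanishes for $t\le t_0$, so by \eqref{flow}
\begin{equation}\label{balance}
\int_{\Omega_+}|G_e^{d(z)}(z)|^2\,dz=\int_{\Omega_+}|G_e^{d_+(z)}(z)|^2\,dz+2\eps\re[P].
\end{equation}
By the Vitali covering lemma, $\Omega_+$ is covered by discs $D(z_i,r_i/2)$ with $r_i=d_+(z_i)$ and $\sum_ir_i^2\lesssim|\Omega_+|$. On such a disc $r_i/2\le d_+\le3r_i/2$. Apply Lemma \ref{size} at level $\vartheta$ instead of level $1$. It shows that $G_e^{d_+(z)}(z)$ has $L^2$ norm $O(\vartheta^{1/p_e}r_i)$ on the disc. Hence the first term on the right of \eqref{balance} is $O(\vartheta^\chi|\Omega_+|)$.

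It remains to prove that $[P]=O(|\Omega_+|)$. Apply Lemma \ref{source} with $Y_z=G_e^t$, so that $\Lambda=1$ and $\beta=0$. With Lemma \ref{boundary} and Proposition \ref{energy} this gives
\[
\Big[\iint\overline{G_e}\,B_e\,g^ag^b\,du_a\,du_b\Big]=O(|\Omega_+|).
\]
The left side is the average of $[P(z+t\theta,t)]$ with respect to a Gaussian probability density in $\theta$. So it suffices to show that
\begin{equation}\label{layer}
\iint|P(z,t)|\,|1_U(z-t\theta,t)-1_U(z,t)|\,\frac{dz\,dt}t\lesssim\jb\theta^C|\Omega_+| .
\end{equation}

Fix $t$. Where the integrand is nonzero, one of the points $z$, $z-t\theta$ lies in the set $\{t\le\tilde d\le(1+|\theta|)t\}$, for $\tilde d=d$ or $\tilde d=d_+$. Since $\tilde d$ is $1$-Lipschitz, this set is covered by $O(t^{-2}|\Sigma_t|)$ discs of radius $t$, where
\[
\Sigma_t:=\{t/2\le\tilde d\le(2+|\theta|)t\}.
\]
On the support of the integrand we have $\rho\lesssim\jb\theta$. By Lemma \ref{size}, $|P|$ has integral $O(\jb\theta^Ct^2)$ over each disc of radius $t$ which meets this support. As $\int|\Sigma_t|\,dt/t\lesssim\jb\theta|\Omega_+|$, we obtain \eqref{layer}.
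\end{proof}

We now estimate $|\Omega_1|$. For each $z\in\Omega_1$ choose a $1$-bad pair $(z',t')$ with $2t'-|z-z'|>d(z)/2$. Then $z\in D(z',2t')$ and $d(z')\le6t'$. By the Vitali covering lemma there are pairs $(z_i,t_i)$ among these such that the discs $D_i:=D(z_i,t_i)$ are disjoint and $|\Omega_1|\lesssim\sum_it_i^2$. On $D_i$ we have $t_i\le d\le7t_i$, and in particular $D_i\subset\Omega_+$.

If $(z_i,t_i)$ is bad for the leaf $[j-1,j]$, then $\mathcal M(|F_j|^2)>1/\pi$ on $D_i$. Here $\mathcal M$ is the uncentred Hardy--Littlewood maximal operator in the variable $z$. If it is bad for an internal edge $e$, and $\eps$ is small, then \eqref{slow} gives
\[
t_i^2\lesssim\int_{D_i}|G_e^{d(z)}(z)|^2\,dz .
\]
We sum in $i$, apply Lemma \ref{mass}, and undo the normalization $\lambda=1$. This gives, for every $\lambda>0$,
\begin{equation}\label{goodlambda}
|\Omega_\lambda|\le K\sum_{j=1}^n\big|\{\pi\mathcal M(|F_j|^2)>\lambda^{2/p_j}\}\big|+K(\vartheta^\chi+\eps)|\Omega_{\vartheta\lambda}|,
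\end{equation}
where $K$ does not depend on $\vartheta$ or $\eps$. Since $\chi>1$, we can fix $\vartheta$ and then $\eps$ so that $K(\vartheta^\chi+\eps)\le\vartheta/2$.

Normalize $\|F_j\|_{L^{p_j}}=1$. Since $p_j\ge2$, the weak type maximal inequality bounds the sum in \eqref{goodlambda} by $O(1/\lambda)$. Hence
\[
\sup_\lambda\lambda|\Omega_\lambda|\le O(1)+\tfrac12\sup_\lambda\lambda|\Omega_\lambda| .
\]
The supremum is finite, by \eqref{apriori} and because $\Omega_\lambda$ is empty for large $\lambda$. It is therefore $O(1)$. If all $p_j>2$, then $\int_0^\infty|\Omega_\lambda|\,d\lambda$ is finite for the same reasons. Integrating \eqref{goodlambda} and using the strong type maximal inequality shows that this integral is $O(1)$.

By \eqref{outside}, $\{|G_{[0,n]}^0|^p>\lambda\}\subset\Omega_\lambda$. This proves Theorem \ref{model}, and with it Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{cor}}

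We may assume that the $f_j$ are Schwartz functions with $L^2$ norm one. Let $I_\omega(x)$ be the integral in the definition of $\mathcal C^\alpha$; it is continuous in $x$. It suffices to prove that $|E|\lesssim\lambda^{-2/n}$ when $E$ is a finite union of disjoint compact intervals, on each of which $|I_\omega|>\lambda$ for a single value of $\omega$. Choose a smooth real function $\omega(x)$ which takes these values on the respective intervals. Choose $b\in C_c^\infty(\R)$ equal to one on $E$, with $\int|b|^2\le2|E|$, and $\phi\in C_c^\infty(\R)$ equal to one on $[0,1]$.

We apply Theorem \ref{main} to $n+1$ functions, with $m$ the indicator of the negative orthant and
\[
\ell_j(x,y):=y+(\alpha_1+\dots+\alpha_j)x\quad(0\le j\le n),\qquad\ell_{n+1}(x,y):=x .
\]
These forms are pairwise independent by hypothesis. For large $R$ let
\begin{gather*}
F_j(u,v):=\phi(u/R)f_j(v-u)\quad(1\le j\le n),\\
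F_{n+1}(u,v):=\phi(u/R)\,b(v)\,e^{-2\pi i\omega(v)u}.
\end{gather*}
Expand the $f_j$ and the $n+1$ copies of $\phi$ in Fourier integrals, with frequencies $\xi_j$ and $\theta_j$ respectively. The arguments of the symbol are then $\zeta_j=\xi_j-\xi_{j+1}+\theta_{j+1}/R$, where $\xi_{n+1}:=\omega(x)$. By dominated convergence,
\[
\lim_{R\to\infty}|T_m(F_1,\dots,F_{n+1})(x,Ry)|=|\phi(y)|^{n+1}\,|b(x)I_{\omega(x)}(x)| .
\]
The right side exceeds $\lambda$ on $E\times[0,1]$. On the other hand, $\prod_j\|F_j\|_{L^2}\lesssim R^{(n+1)/2}|E|^{1/2}$. Theorem \ref{main} and Fatou's lemma give $|E|\lesssim(\lambda^{-1}|E|^{1/2})^{2/(n+1)}$, which is the desired bound. \qed

\section{Appendix: Proof of Proposition \ref{trace}}

Let $(e_i)$ and $(e_k')$ be orthonormal eigenbases of $Y_1^*Y_1$ and $Y_2Y_2^*$, with eigenvalues $x_i^2$ and $y_k^2$. Both operators are at most $M_2$, and $M\mapsto M(M+s)^{-1}$ preserves order. We may therefore replace the two occurrences of $M_2$ in the definition of $Q(M_2;H_2)$ by these two operators, without increasing the integral. By \eqref{integral},
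\begin{equation}\label{pair}
\pi\sum_{x_i,y_k>0}\frac{x_i^2y_k^2}{x_i+y_k}\,|\langle H_2e_k',e_i\rangle|^2\le Q(M_2;H_2).
\end{equation}
Since $x_i+y_k\le2\|M_2\|^{1/2}$, this implies \eqref{trace-1}.

For $r\in\mathbb Z$ let $Y_i^r$ be the part of the singular value decomposition of $Y_i$ with singular values in $(2^{r-1},2^r]$, and let $Y_i^{\le r}:=\sum_{r'\le r}Y_i^{r'}$. From \eqref{pair} we have
\begin{equation}\label{levels}
\sum_r2^{-r}\big(\|Y_1^rH_2Y_2^{\le r}\|_2^2+\|Y_1^{\le r}H_2Y_2^r\|_2^2\big)\lesssim Q(M_2;H_2),
\end{equation}
and similarly at the other two vertices.

Decompose all three operators in the trace in \eqref{trace-2}. Group the terms according to the largest level $r$ and the first index at which it occurs. Up to a cyclic permutation, each group is
\[
\tr\big(H_1Y_1^rH_2Y_2^{\le r}H_3Y_3^{\le r}\big),
\]
possibly with $\le r-1$ in place of $\le r$. This change only decreases the norms below. Write $Y_1^r=Y_1^rZY_1^r$, where $Z$ is the pseudo-inverse of $Y_1^r$, so that $\|Z\|\le2^{1-r}$. By cyclicity, the trace is at most
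\[
2^{1-r}\,\|H_3\|\,\|Y_3^{\le r}H_1Y_1^r\|_2\,\|Y_1^rH_2Y_2^{\le r}\|_2
\]
in absolute value. Summing in $r$ by the Cauchy--Schwarz inequality and \eqref{levels} gives \eqref{trace-2}. \qed

\end{document}
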